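# Two primes and three powers of 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every large even integer is the sum of two primes and three powers of 2. The proof uses the recently established Riemann hypothesis for Dirichlet $L$-functions. From that input Li and Liu obtained five powers, while three powers had also required the Elliott–Halberstam conjecture.

## (0). Summary

Linnik's approximation to Goldbach's problem asks for the least $K$ such that every large even integer is a sum of two primes and $K$ powers of 2. We show that $K\le 3$.

**Theorem.** *For every sufficiently large even $N$, the equation*
$$N=p+p'+2^{a_1}+2^{a_2}+2^{a_3}\tag{0.1}$$
*has $\gg N\log N$ solutions in primes $p,p'$ and positive integers $a_1,a_2,a_3$.*

We use GRH, the statement that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>\frac12$. A proof formalized in Lean was released by Alpöge and Claude in November 2026; see [Liu, Theorem 1.1] and [Ba] for written accounts. These are preprints, and a reader who prefers not to rely on them should regard the Theorem as conditional on GRH. It enters only through (2.1).

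Linnik [Lin] proved that $K$ exists. Under GRH, the value 7 is due to Heath-Brown and Puchta [HB-P] and to Pintz and Ruzsa [P-R], the value 6 to Johnston and Trudgian [J-T], and the value 5 to Li and Liu [L-L]. Without GRH, [L-L] proves 6 and announces 5. Assuming the Elliott–Halberstam conjecture, 4 is obtained in [J-T], and 3 is reported in [M] (using GRH as well). Our method gives neither $K=2$ nor an asymptotic formula.

Let $S$ be the exponential sum over primes and $G$ the normalized sum over powers of 2. The established method discards a very small set on which $|G|$ is large, and elsewhere uses a sieve bound for $\int|SG|^2$. This allows $|S|^2$ a mass of order $t^{-2}$, relative to the main term, on the set where $|G|\approx t$. We add two estimates.

The first (§5) bounds that mass by about 8, however small the fixed number $t>0$ is. It needs only four-point correlations of a Selberg majorant, in a Cauchy–Schwarz argument of the kind used in [G-T] and [C-F-Z].

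The second (§4) is a bilinear estimate on the same set. We majorize the set by a high power of a lacunary sum, and pay for the $\ell^1$-norm of its Fourier coefficients with a saving that comes from the zeros of $L$-functions. A similar exchange is used for primes with prescribed digits in [Bo]. The bilinear estimate lets us subtract a sieve approximation from the primes before applying the first bound. The constant 8 then drops to 5, and to 0.96 and 0 at higher levels.

## 1. The Weighted Count

Write $L=\log N$, $e(x)=\exp(2\pi ix)$ and $\widehat F(\alpha)=\sum F(n)e(n\alpha)$. The symbol $\mathbb E$ denotes an average.

Fix a small $\delta>0$ and put $y_0=\delta^4$. Next fix $\xi>0$, small in terms of $\delta$, and then an integer $P$ depending on $\xi$. All $o(1)$ terms refer to $N\to\infty$ with these parameters fixed. Constants in $O(\delta)$ and $O(\xi)$ are absolute. Set
$$W=2(2^P-1),\qquad \theta=\frac{\phi(W)}W,\qquad \mathfrak p(h)=\prod_{p\mid h,\ p\nmid W}\Big(1+\frac{100}p\Big).$$
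Exponents of 2 range over $[1,J]$, where $J$ is the largest multiple of $P$ with $2^J\le NL^{-10}$. Note that $2^a \bmod W$ depends only on $a \bmod P$.

We choose $P$ so that all primes $p\le1/\xi$ divide $W$ and
$$\mathbb E\big[1_{h\ne0}(\mathfrak p(h)-1)\big]\le\xi+o(1)\tag{1.1}$$
whenever $h=h_0\pm2^a$, with $|h_0|\le N$ and $a$ uniform in one class mod $P$.

To see that this is possible, let $\ell(m)=\sum_{p\mid 2^m-1}1/p$. Erdős [E] proved that $\sum_{d\mid2^m-1}1/d\ll\log\log m$, so $\ell(m)\le\log\log\log m+O(1)$. For large $T$, the pigeonhole principle gives $P=(T!)^j$, $1\le j\le T$, with
$$\ell(P\cdot T!)-\ell(P)\ll T^{-1}\log\log T.$$
All primes up to $T$ divide $W$. Let $t(d)$ be the order of $2^P$ mod $d$, and consider
$$\sum_{d>1,\ (d,W)=1}\frac{\mu^2(d)}{t(d)}\prod_{p\mid d}\frac{100}p.\tag{1.2}$$
If $t(d)\le V$, then $d\mid 2^{P\cdot V!}-1$. Hence the terms with $t(d)\le T$ contribute $O(T^{-1}\log\log T)$. For $V=2T,4T,\dots$, those with $V/2<t(d)\le V$ contribute $O(V^{-1}(\log V)^{100})$. So (1.2) is less than $\xi$ for large $T$.

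In (1.1), the primes $p>L$ change $\mathfrak p(h)$ by a factor $1+o(1)$. Expand the remaining product and use $\mathbb P(d\mid h)\le 1/t(d)+P/J$. The terms $P/J$ add up to $O(P(\log L)^{100}/L)$, and (1.1) follows.

For $1\le s\le P$, put
$$G_s(\alpha)=\frac PJ\sum_{a\equiv s\ (P)}e(2^a\alpha),\qquad G=\mathbb E_sG_s,\qquad \Phi=\mathbb E_s|G_s|^2.$$
Then $|G|^2\le\Phi\le1$, and $\Phi$ is even with period $1/W$. The power $\Phi^k$ is the characteristic function of a random multiple $h$ of $W$. This $h$ is a sum of $k$ independent differences $2^a-2^{a'}$ with $a\equiv a' \pmod P$. For fixed $k$ it satisfies (1.1), by conditioning. Zygmund's moment inequality for lacunary series [Z, Ch. V, §8] gives
$$\mathbb P(h=0)=\int_0^1\Phi^k\ll_{k,P}L^{-k}.\tag{1.3}$$

Fix a smooth $\omega\ge0$ supported in $[\frac14,\frac34]$, with $\omega(x)=\omega(1-x)$ and $\int\omega^2=1$, whose Fourier transform is $O(\exp(-|x|^{1/2}))$. Let $\Lambda'(n)=\log n$ for prime $n$ and $0$ otherwise. Put
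$$f(n)=\Lambda'(n)\omega(n/N),\qquad S=\widehat f.$$
For a sequence $F$, define the measure
$$\sigma_F(Z)=\frac\theta N\int_Z|\widehat F|^2,\qquad\text{and write }\sigma=\sigma_f.$$

As in [E-S], residue classes will be treated separately. Let $\Lambda_W=\theta^{-1}1_{(n,W)=1}$ and
$$\rho_1(n)=\mathbb E_a\Lambda_W(n-2^a),\qquad \rho_2(n)=\mathbb E_a\rho_1(n-2^a),$$
$$u(n)=\min\big(\delta^{-1},\,(\rho_1(n)\rho_2(N-n))^{-1/2}\big).$$
Let $Z\subset\mathbb R/\mathbb Z$ be symmetric and invariant under translation by $1/W$. Denote by $F_j^Z$ the sequence with Fourier transform $1_ZSG^j$, and put
$$\mathcal C(Z)=\sum_nu(n)F_1^Z(n)F_2^Z(N-n).\tag{1.4}$$
Thus $\mathcal C(\mathbb R/\mathbb Z)$ counts solutions of (0.1) with nonnegative weights of size $O_\delta(1/L)$.

Let $S_r$ be the part of $S$ with $n\equiv r\pmod W$. By the invariance of $Z$,
$$\mathcal C(Z)=\int_Z\mathbb E_{s_1,s_2,s_3}\sum_{r,r'}u(n)\,G_{s_1}G_{s_2}G_{s_3}S_rS_{r'}\,e(-N\alpha)\,d\alpha,$$
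where $r,r'$ are reduced classes satisfying
$$n:=r+2^{s_1}\equiv N-r'-2^{s_2}-2^{s_3}\pmod W.$$
In particular, $\mathcal C$ is additive in $Z$. By Cauchy–Schwarz, the squared modulus of the integrand is at most
$$\Big(\mathbb E\sum_{r,r'}\frac{|S_rG_{s_1}|^2}{\rho_2(N-n)}\Big)\Big(\mathbb E\sum_{r,r'}\frac{|S_{r'}G_{s_2}G_{s_3}|^2}{\rho_1(n)}\Big).$$
Given $r,s_1$, the class $r'$ is reduced for a proportion $\theta\rho_2(N-n)$ of the pairs $(s_2,s_3)$. Given $r',s_2,s_3$, the class $r$ is reduced for a proportion $\theta\rho_1(n)$ of the $s_1$. The two factors are therefore at most $\theta\Phi\sum|S_r|^2$ and $\theta\Phi^2\sum|S_r|^2$.

The functions $\sum|S_r|^2$ and $|S|^2$ have the same integral against any function of period $1/W$. Hence
$$|\mathcal C(Z)|\le N\int_Z\Phi^{3/2}\,d\sigma.\tag{1.5}$$
Where $\Phi$ is very small we use instead Romanov's bound $\int|SG|^2\ll N$ (see [P-R]). Applying Cauchy–Schwarz to (1.4),
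$$|\mathcal C(Z)|\le\delta^{-1}y_0^{1/2}\int_0^1|SG|^2\ll\delta N\qquad\text{if }Z\subset\{\Phi\le y_0\}.\tag{1.6}$$

## 2. Major Arcs Contribution

Under GRH, for $\chi$ mod $q$, $q\le N$ and $1/N\le\Delta\le\frac12$, one has
$$\int_{-\Delta}^\Delta\Big|\sum_n\big(\Lambda(n)\chi(n)-1_{\chi=\chi_0}\big)\omega(n/N)e(n\beta)\Big|^2d\beta\ll N\Delta L^4.\tag{2.1}$$
This standard estimate follows from Gallagher's lemma [Ga] and the Selberg–Prachar bound for primes in short intervals [Pr].

Let $\Omega(\beta)=\sum\omega(n/N)e(n\beta)$. It is $O(N^{-10})$ for $\|\beta\|\ge L^3/N$. Expand $e(an/q)$ in characters and use $|\tau(\chi)|^2\le q$. For $(a,q)=1$ this gives
$$S\Big(\frac aq+\beta\Big)=\frac{\mu(q)}{\phi(q)}\Omega(\beta)+S_{a,q}(\beta)+S'\Big(\frac aq+\beta\Big),$$
$$\sum_{(a,q)=1}\int_{-\Delta}^\Delta|S_{a,q}|^2\ll qN\Delta L^4,\qquad\int_0^1|S'|^2\ll N^{1/2}L^2.\tag{2.2}$$
Here $S'$ accounts for higher prime powers.

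Put $R=N^{1/2}L^{-10}$. Let $\mathfrak M$ consist of the points within $L^3/N$ of some $b/q+j/W$ with $q\le R$. Let $\mathfrak M_0$ be the part with $q=1$, and $\mathfrak m$ the complement of $\mathfrak M$. These sets are symmetric and invariant under translation by $1/W$. The centres have denominators at most $RW$, so distinct arcs are disjoint. The two error terms in (2.2) have total square integral $o(N)$ on $\mathfrak M$.

In particular, $1_{\mathfrak M_0}S$ differs from the transform of $\Lambda_W(n)\omega(n/N)$ by $o(\sqrt N)$ in $L^2$. Hence
$$\frac{\mathcal C(\mathfrak M_0)}N=\mathbb E_{n\,(W)}\,u(n)\rho_1(n)\rho_2(N-n)+o(1)\ge\mathbb E_{n\,(W)}\sqrt{\rho_1(n)\rho_2(N-n)}-\delta-o(1).$$

Let $\mathfrak S(h)$ be the prime pair singular series. Its average over the nonzero values of
$$h=2^{a_1}+\dots+2^{a_j}-2^{a_{j+1}}-\dots-2^{a_{2j}}$$
tends to $2(1+A_j)$, where $A_1<0.27926$ and $A_2<0.05549$. This is [K-P, Theorem 2], also recorded in [J-T, §3.1].

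For $h\ne0$ we have $\mathbb E_n\Lambda_W(n)\Lambda_W(n+h)\le(1+O(\xi))\mathfrak S(h)$. So on the odd classes mod $W$, the function $\rho_j/2$ has mean 1 and mean square at most $1+A_j'$, where $A'_1=0.28$ and $A'_2=0.056$. On the even classes it vanishes.

By Hölder's inequality, the unit vector $\sqrt{\rho_j/2}$ has mean at least $(1+A_j')^{-1/2}$ on the odd classes. Its angle with the constant function is thus at most $\arctan\sqrt{A_j'}$. As $N$ is even, $n\mapsto N-n$ permutes the odd classes. Adding the two angles, and noting that
$$\frac{1-\sqrt{0.28\cdot0.056}}{\sqrt{1.28\cdot1.056}}>0.752,$$
we obtain
$$\mathcal C(\mathfrak M_0)\ge(0.752-\delta-o(1))N.\tag{2.3}$$

On $\mathfrak M\setminus\mathfrak M_0$, the main terms have squarefree denominators $q_1d$ with $q_1\mid W$, $(d,W)=1$ and $d>1$. The function $\Phi$ has period $1/W$ and varies by $O(L^{-7})$ on each arc. Also $\sum_{q_1\mid W}\mu^2(q_1)/\phi(q_1)=1/\theta$. If $h$ has characteristic function $\Phi^2$, then $\sum_{a\,(d)}\Phi^2(a/d)=d\,\mathbb P(d\mid h)$. Therefore
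$$\int_{\mathfrak M\setminus\mathfrak M_0}\Phi^2d\sigma\le2\sum_{\substack{1<d\le N\\(d,W)=1}}\frac{\mu^2(d)\,d}{\phi(d)^2}\,\mathbb P(d\mid h)+o(1)\le2\xi+o(1),\tag{2.4}$$
by (1.1) for $h\ne0$ and (1.3) for $h=0$.

We shall need one further consequence of (2.2). If $2\le M\le R$ and $1\le|h|\le N/M$, then
$$\int_{\mathfrak m\cap\{\|h\alpha\|\le1/M\}}|S|^2\ll \frac{N^{1+o(1)}}M.\tag{2.5}$$
Indeed, here $\alpha=a/q+\beta$ with $q\mid h$ and $|\beta|\le\Delta=1/(|h|M)$, so the errors in (2.2) are acceptable. The main terms with $q\le R$ are negligible on $\mathfrak m$. Each divisor $q>R$ contributes $O(N/\phi(q))$.

## 3. Minor Arcs Analysis

In view of (1.5), we need to bound $\sigma(E_y)$, where
$$E_y=\mathfrak m\cap\{\Phi>y\}.$$
Call $n$ *$\kappa$-rough* if it has no prime factor $p\le N^\kappa$, and let $1_\kappa$ be the indicator of such integers. Put
$$\gamma(y)=\tfrac12(1+0.923\,y),\qquad\kappa(y)=1.739\,y^2\log_2(1/y).$$
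Both functions increase on $(0,0.37]$. Let $\kappa_0=\kappa(y_0)/2$ and $D=N^{1/8-\delta}$. The next two estimates are proved in §4 and §5.

**Estimate A.** *Fix $0<y\le0.37$, $0<\kappa<\kappa(y)$ and $\gamma<\gamma(y)$. Let $\widehat g=1_{E_y}S$, and let*
$$T(n)=1_\kappa(n)\sum_{m\mid n,\ m\le N^\gamma}c_m,\qquad|c_m|\le N^{o(1)}.$$
*Then $\sum_nT(n)\omega(n/N)g(n)=o(N)$.*

**Estimate B.** *There is a function $\lambda(n)=\sum_{d\mid n,\,d\le D}\lambda_d$, with $\lambda_1=1$ and $|\lambda_d|\le1$, having the following property. Let $F$ be real, with $|F|\le BL$, and supported on $\kappa_0$-rough $n\in[\frac N4,\frac{3N}4]$ with $\lambda(n)\neq0$. If $\xi$ is small enough in terms of $\delta$ and $B$, then*
$$(1-\delta)\,\sigma_F(\{\Phi>y_0\})\le\mathcal E(F)+\delta+o(1),\qquad\mathcal E(F)=\frac1{N\log D}\sum_{\lambda(n)\ne0}\frac{F(n)^2}{\lambda(n)^2}.$$

Suppose that $y\ge y_0$, that $T$ is as in A, and that $F(n)=f(n)-T(n)\omega(n/N)$ is as in B. Then
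$$\sigma(E_y)=\frac\theta N\sum fg=\frac\theta N\sum Fg+o(1)\le\sigma_F(E_y)^{1/2}\sigma(E_y)^{1/2}+o(1).$$
Consequently
$$(1-\delta)\,\sigma(E_y)\le\mathcal E(F)+\delta+o(1).\tag{3.1}$$
We make three choices of $T$. In each, $B$ depends only on $\delta$, since a $\kappa_0$-rough $n\le N$ has at most $1/\kappa_0$ prime factors.

First let $y_0\le y\le0.28$. Put $Y=N^{\gamma(y)-1/8}$ and
$$\Lambda_Y(n)=\sum_{d\mid n,\ d\le Y}\mu(d)\log(Y/d),\qquad T=1_{\kappa_0}\lambda\Lambda_Y.$$
This is admissible because $DY=N^{\gamma(y)-\delta}$. Since $\lambda=1$ on primes exceeding $D$,
$$F(n)=\omega(n/N)\,1_{\kappa_0}(n)\,\lambda(n)\big(\Lambda'(n)-\Lambda_Y(n)\big).$$
Graham [Gr] proved that $\sum_{n\le x}\Lambda_Y(n)^2=x\log Y+O(x)$ for $Y\le x$. Also $\Lambda_Y(p)=\log Y$ for $p>Y$. With the prime number theorem this gives
$$\sum\omega(n/N)^2\big(\Lambda'(n)-\Lambda_Y(n)\big)^2=N\log(N/Y)+O(N).$$
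Hence $\mathcal E(F)\le\log(N/Y)/\log D+o(1)$, and
$$\sigma(E_y)\le5-3.69\,y+O(\delta)+o(1)\qquad(y_0\le y\le0.28).\tag{3.2}$$

Next let $y=0.28$, so that $\kappa(y)>0.2503$ and $\gamma(y)>0.6292$. Take $\kappa=\frac14$ and $\gamma=0.629$. Let the nonzero coefficients be
$$c_1=L,\qquad c_p=-L\quad(p\le N^{1/2}),\qquad c_{pp'}=2L\quad(p<p',\ pp'\le N^{0.629},\ pp'^2\le N).$$
A $\frac14$-rough $n\in[\frac N4,\frac{3N}4]$ has at most three prime factors. For prime $n$ we have $F(n)=O(1)$. Only $O(N/L^2)$ of these $n$ have two prime factors, counted with multiplicity, within a factor 4 of each other. These two cases contribute $O(N)$ to $\sum F^2$.

For the remaining $n$, list the prime factors in increasing order.

- If $n=p_1p_2$, then $p_1\le N^{1/2}<p_2$, and $T(n)=0$.
- If $n=p_1p_2p_3$, then every $p_i\le N^{1/2}$, and $p_1p_2^2\le N<p_1p_3^2$. So $T(n)=0$ when $p_1p_2\le N^{0.629}$. Otherwise $T(n)=-2L$ and $p_3<N^{0.371}$.

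By the prime number theorem,
$$\sum F^2\le\Big(\frac46+o(1)\Big)NL\iint\frac{dx_1\,dx_2}{x_1x_2x_3},$$
the integral being over $x_1+x_2+x_3=1$ with all $x_i\le0.371$. This triangle has area $0.113^2/2$, and on it $x_1x_2x_3\ge0.371^2\cdot0.258$. So the integral is less than $0.18$, and (3.1) gives
$$\sigma(E_{0.28})\le0.96+O(\delta)+o(1).\tag{3.3}$$

Finally let $y=0.37$, so that $\kappa(y)>0.34$. Use the same coefficients with $\kappa=\frac13$. Products of three primes no longer occur, so $\sum F^2\ll N$ and
$$\sigma(E_{0.37})\le O(\delta)+o(1).\tag{3.4}$$

## 4. Further Estimates (I)

We prove Estimate A. The first step is the bound
$$\operatorname{meas}\{\Phi\ge t\}\le\exp(-0.64\,tJ+o(J)),\quad\text{uniformly for }0\le t\le1.\tag{4.1}$$
The identity and the concavity argument below are used for $G$ itself in [L-L, §5].

Take complex numbers $\tau_s$, indexed mod $P$, and put $x_a=\operatorname{Re}(\bar\tau_ae(2^a\alpha))$. Translation by $2^{-a-1}$ reverses the sign of $x_a$ and fixes $x_{a'}$ for $a'>a$. Removing the factors in increasing order of $a$, we find
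$$\int_0^1\exp\sum_a(x_a-\log\cosh x_a)\,d\alpha=\int_0^1\prod_a(1+\tanh x_a)\,d\alpha=1.\tag{4.2}$$
Over $a\equiv s$, the mean of $x_a^2$ is at most $\frac12|\tau_s|^2(1+|G_{s+1}|)+o(1)$. Since $\log\cosh\sqrt x$ is concave, the exponent in (4.2) is at least
$$J\,\mathbb E_s\Big[\operatorname{Re}(\bar\tau_sG_s)-\log\cosh\Big(|\tau_s|\sqrt{\tfrac12(1+|G_{s+1}|)}\Big)\Big]-o(J).\tag{4.3}$$
The supremum of the bracket over $\tau_s$ is $\mathcal D(z_s)$, where
$$z_s=\frac{2|G_s|^2}{1+|G_{s+1}|},\qquad\mathcal D(z)=\sum_{j\ge1}\frac{z^j}{2j(2j-1)}\quad(=\infty\text{ for }z>1).$$
We have $|G_s|^2\le\frac12z_s+\frac14z_s^2+\frac14|G_{s+1}|^2$. Averaging over $s$ gives $\Phi\le\mathbb E_s\,z_s(2+z_s)/3$.

Moreover $\mathcal D(z)\ge0.64\,z(2+z)/3$. To check this, it suffices that
$$\frac{11}{150}-\frac{13z}{100}+\frac{z^2}{30}+\frac{z^3}{56}+\frac{z^4}{90}\ge0\quad\text{on }[0,1].$$
This polynomial is convex. At $z=0.85$ its value exceeds $0.003$ and its slope lies in $(-0.008,0)$, so its tangent there is positive on $[0,1]$.

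Thus $\mathbb E_s\mathcal D(z_s)\ge0.64\,\Phi$ for every vector $(G_s)$ in the closed unit polydisc. Given $\varepsilon>0$, compactness provides finitely many choices of $(\tau_s)$, one of which always makes the average in (4.3) exceed $0.64\,\Phi-\varepsilon$. Markov's inequality and (4.2) now give (4.1).

Since $0.64/\log2>0.923$ and $0.64\exp(1)>1.739$, it follows that for $1\le k\ll L$
$$\operatorname{meas}E_y\le N^{1-2\gamma(y)+o(1)},\qquad\int_0^1\Phi^k\le N^{o(1)}\frac{k!}{(0.64J)^k}\le N^{o(1)}\Big(\frac k{1.739J}\Big)^k.\tag{4.4}$$

Consider first linear sums. Detect $m\mid n$ by additive characters and reduce the fractions. With $I(a/q)$ the arc of radius $L^3/N$ about $a/q$, we get for $X\le N$
$$\sum_{m\le X}\Big|\sum_{m\mid n}\omega(n/N)g(n)\Big|\ll 1+NL\sum_{q\le X}\frac1q\sum_{(a,q)=1}\int_{E_y\cap I(a/q)}|S|.$$
The terms with $q\le R$ vanish, since $E_y\subset\mathfrak m$. For $Q\ge R$, a point lies in at most $Q^2N^{-1+o(1)}$ of the arcs with $Q<q\le2Q$. Also $\int_{E_y}|S|\le N^{1-\gamma(y)+o(1)}$, by (4.4) and Cauchy–Schwarz. Therefore
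$$\sum_{m\le X}\Big|\sum_{m\mid n}\omega(n/N)g(n)\Big|\ll XN^{1-\gamma(y)+o(1)}.\tag{4.5}$$

We turn to bilinear sums
$$\mathcal B=\sum_{M<m\le2M}\ \sum_{l\le N/M}a_mb_l\,g(ml),\qquad N^\varepsilon\le M\le N^{\kappa(y)-\varepsilon},$$
with $|a_m|,|b_l|\le N^{o(1)}$. For an integer $k\ll L$, majorize $1_{E_y}$ by
$$\Theta=(\Phi/y)^k=\sum_{|h|\le N}w(h)e(h\alpha),\qquad w\ge0,\quad\sum w(h)=y^{-k}.$$
Put
$$V(\beta)=\sum_{M<m\le2M}\frac1m\sum_{j\,(m)}\Theta\Big(\frac{\beta+j}m\Big)=\sum_{|h|\le N/M}v(h)e(h\beta),\qquad v(h)=\sum_{M<m\le2M}w(mh).$$
Then $V\ge0$ and $v(0)\ll Mw(0)$. By the divisor bound, $\sum_{h\ne0}v(h)\le N^{o(1)}y^{-k}$.

The sequence $l\mapsto g(ml)$ has Fourier transform $\frac1m\sum_{j\,(m)}\widehat g(\frac{\beta+j}m)$. Apply Cauchy–Schwarz in $l$, then Parseval's identity, then Cauchy–Schwarz in $(m,j)$. Substituting $\beta=m\alpha$, we arrive at
$$|\mathcal B|^2\le\frac{N^{1+o(1)}}M\int_{E_y}|S(\alpha)|^2\sum_{M<m\le2M}V(m\alpha)\,d\alpha.$$
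Majorize the range of $m$ by a nonnegative smooth weight whose Fourier transform is $O(M)$ and supported in $[-1/M,1/M]$. Poisson summation gives
$$\sum_{M<m\le2M}V(m\alpha)\ll M\sum_hv(h)\,1_{\|h\alpha\|\le1/M}.$$
Use Parseval's identity for $h=0$ and (2.5) for $h\ne0$. The result is
$$|\mathcal B|^2\le N^{2+o(1)}\big(Mw(0)+y^{-k}/M\big).\tag{4.6}$$

Let $k$ be the largest integer with $y^{-k}(1-\varepsilon)^{-k/2}\le M$. Then $k\asymp L$. The upper bound on $M$ gives $k\le(1-\varepsilon)\,1.739\,y^2J$ for large $N$. So (4.4) yields $w(0)\le N^{o(1)}(1-\varepsilon)^ky^k$, and both terms in the bracket of (4.6) are at most $N^{o(1)}(1-\varepsilon)^{k/2}$. Hence, for some $\eta=\eta(\varepsilon,y)>0$,
$$\mathcal B\ll N^{1-\eta}.\tag{4.7}$$

Estimate A now follows by a standard sieve decomposition (cf. [Ha, Ch. 3]). Fix $\varepsilon$ with $\gamma+\varepsilon<\gamma(y)$ and $\kappa+2\varepsilon<\kappa(y)$. For $m\mid n$ write
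$$1_\kappa(n)=1_\kappa(m)\sum_d\mu(d),$$
where $d\mid n/m$ and all prime factors of $d$ are at most $N^\kappa$. The terms with $d\le N^\varepsilon$ are covered by (4.5).

If $d>N^\varepsilon$, list its prime factors in increasing order, and let $d_1$ be the shortest initial product exceeding $N^\varepsilon$. Then $N^\varepsilon<d_1\le N^{\varepsilon+\kappa}$. The variable $d_1$ is linked to the others only by the factor $\omega(n/N)$ and by the condition that the primes of $d/d_1$ exceed those of $d_1$. Mellin inversion removes the first link at cost $O(1)$. Fourier inversion of an interval removes the second at cost $O(L)$. What remains is covered by (4.7), and Estimate A is proved.

## 5. Further Estimates (II)

We prove Estimate B. Let $z=\exp\sqrt L$ and $\Pi=\prod_{p\le z}p$. Let $\lambda_d$ be Selberg's weights on the squarefree $d\le D$ coprime to $\Pi$. By [H-R, Ch. 3], $\lambda_1=1$, $|\lambda_d|\le1$ and
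$$\sum_{d,d'}\frac{\lambda_d\lambda_{d'}}{[d,d']}=\frac1H,\qquad H=\sum_{d\le D,\ (d,\Pi)=1}\frac{\mu^2(d)}{\phi(d)}\ge\frac{\phi(\Pi)}\Pi\log D.$$
Define
$$\nu(n)=\frac{H\,\Pi}{\phi(\Pi)}\,1_{(n,\Pi)=1}\,\lambda(n)^2.$$
Then $\nu\ge\lambda^2\log D$ on the support of $F$.

Let $I=[\frac N8,\frac{7N}8]$. For $1\le k\le4$, let $h_1,\dots,h_k$ be distinct multiples of $W$ of size $o(N)$, occupying $r_p$ classes mod $p$. We claim that
$$\sum_{n\in I}\prod_i\nu(n+h_i)=|I|\prod_{p\le z}\Big(1-\frac{r_p}p\Big)\Big(1-\frac1p\Big)^{-k}+o(N).\tag{5.1}$$

Expanding the squares gives conditions $m_i\mid n+h_i$, with $m_i=[d_i,d_i']$. If compatible, these define one class to a modulus $m\le D^8=N^{1-8\delta}$ coprime to $\Pi$. By the fundamental lemma [H-R, Theorem 2.5], sifting this class by the primes up to $z$ leaves
$$\frac{|I|}m\prod_{p\le z}\Big(1-\frac{r_p}p\Big)\Big(1+O\big(\exp(-\delta\sqrt L)\big)\Big)$$
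elements. The sum of $1/m$ over all the $d_i,d_i'$ is $L^{O(1)}$, so these errors are negligible.

In a compatible system, a prime dividing two of the $m_i$ exceeds $z$ and divides some $h_i-h_j$. There are $O(L)$ such primes, so these systems contribute $L^{O(1)}/z$ to the sum of $1/m$. The same bound holds for the terms of $(\sum\lambda_d\lambda_{d'}/[d,d'])^k$ in which the $m_i$ are not pairwise coprime. The sum over the weights is therefore $H^{-k}+O(L^{O(1)}/z)$, which proves (5.1).

For $p\mid W$ we have $r_p=1$. Any other prime exceeds $1/\xi$. Its factor in (5.1) is $1+O(p^{-2})$, unless it divides some $h_i-h_j$, when the factor lies between $1-O(p^{-2})$ and $(1+100/p)^{1/6}$. There are at most six differences, so
$$\sum_{n\in I}\prod_i\theta\nu(n+h_i)=\theta|I|\Big(1+O\Big(\xi+\sum_{i<j}(\mathfrak p(h_i-h_j)-1)\Big)\Big)+o(N).\tag{5.2}$$
In the same way, the upper bound sieve [H-R, Theorem 2.2] gives
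$$\sum_n\prod_i\theta|F(n+h_i)|\ll_{\delta,B}\theta N\Big(1+\sum_{i<j}(\mathfrak p(h_i-h_j)-1)\Big).\tag{5.3}$$
The implied constants in (5.2) and (5.3) do not depend on $W$.

Let $h,h',l,l'$ be independent, each with characteristic function $\Phi^{300}$. Write $\mathcal AF(n)=\mathbb E\,F(n+h)$. We shall average (5.2) and (5.3) over shifts formed from these variables, and (1.1) applies to each difference of two shifts. By (1.3), two shifts coincide with probability $O_P(L^{-300})$. Such cases are negligible, since moments of the divisor function give $\sum_{n\le N}\nu(n)^4\ll NL^{263}$.

From (5.3) we obtain
$$\|\mathcal A\theta F\|_2^2+\|\mathcal A\theta F\|_4^4\ll_{\delta,B}\theta N.\tag{5.4}$$
Put $\nu_0=\theta\nu-1_{(n,W)=1}$. Expanding into sixteen terms, whose main terms in (5.2) cancel, we get for large $N$
$$\mathcal U:=\mathbb E\sum_{n\in I}\nu_0(n-h-l)\,\nu_0(n-h'-l)\,\nu_0(n-h-l')\,\nu_0(n-h'-l')\ll\xi\theta N.\tag{5.5}$$

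Choose $j=j(\delta)$ so that $\psi(x)=1-(1-x^{600})^j$ is at least $1-\delta$ on $[y_0,1]$. Note that $0\le\psi\le1$ on $[0,1]$. Define
$$\widehat{g_0}=\theta\,\psi(\Phi)\widehat F,\qquad\mathcal M=\int\psi(\Phi)\,d\sigma_F=\frac1N\sum Fg_0.$$
The sequence $g_0$ is real, is supported on integers coprime to $W$, and satisfies $\sum g_0^2\le\theta N\mathcal M$. By Cauchy–Schwarz,
$$\mathcal M^2\le\mathcal E(F)\cdot\frac1N\sum\nu g_0^2\le\mathcal E(F)\Big(\mathcal M+\frac1{\theta N}\Big|\sum\nu_0g_0^2\Big|\Big).\tag{5.6}$$

It remains to bound the last sum. By the form of $\psi$, we have $g_0=\mathcal Ag_1$, where $g_1$ is obtained from $\mathcal A\theta F$ by applying a polynomial in $\mathcal A$ that depends only on $\delta$. So $g_1$ also satisfies the bounds (5.4). Now
$$\sum\nu_0g_0^2=\mathbb E_l\sum_ng_1(n)\,\mathbb E_h\,\nu_0(n-h)g_1(n-h+l).$$
Apply Cauchy–Schwarz in $(n,l)$, replace $n$ by $n-l$, and apply Cauchy–Schwarz in $(n,h,h')$:
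$$\begin{aligned}\Big|\sum\nu_0g_0^2\Big|^2&\le\|g_1\|_2^2\ \mathbb E_{h,h'}\sum_{n\in I}g_1(n-h)g_1(n-h')\,\mathbb E_l\,\nu_0(n-h-l)\nu_0(n-h'-l)\\&\le\|g_1\|_2^2\,\|g_1\|_4^2\ \mathcal U^{1/2}\ \ll_{\delta,B}\ \xi^{1/2}(\theta N)^2.\end{aligned}$$
For $\xi$ small enough, (5.6) becomes $\mathcal M^2\le\mathcal E(F)(\mathcal M+\delta)$, whence $\mathcal M\le\mathcal E(F)+\delta$. Since $\mathcal M\ge(1-\delta)\sigma_F(\{\Phi>y_0\})$, this proves Estimate B.

## 6. Conclusion of the Argument

Partition the circle into $\mathfrak M_0$ and the three invariant sets
$$Z_1=\{\Phi\le y_0\}\setminus\mathfrak M_0,\qquad Z_2=(\mathfrak M\setminus\mathfrak M_0)\cap\{\Phi>y_0\},\qquad Z_3=E_{y_0}.$$
By (1.6), $\mathcal C(Z_1)\ll\delta N$. By (1.5) and (2.4), $|\mathcal C(Z_2)|\le(2\xi\delta^{-2}+o(1))N$, which is $O(\delta N)$ when $\xi\le\delta^3$.

For $Z_3$, (1.5) gives
$$\frac{|\mathcal C(Z_3)|}N\le\frac32\int_0^1y^{1/2}\,\sigma\big(E_{\max(y,y_0)}\big)\,dy.$$
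The quantity $\sigma(E_y)$ decreases in $y$ and is bounded at $y=y_0$. We may therefore pass to the upper limit under the integral and insert (3.2)–(3.4). Up to $O(\delta)+o(1)$, the right side is at most
$$0.28^{3/2}\big(5-0.6\cdot3.69\cdot0.28\big)+0.96\big(0.37^{3/2}-0.28^{3/2}\big)<0.649+0.074=0.723.$$
Together with (2.3), this gives
$$\mathcal C(\mathbb R/\mathbb Z)\ge\big(0.752-0.723-O(\delta)-o(1)\big)N>\frac N{50}$$
for a small absolute $\delta$ and all large even $N$. Each solution of (0.1) has weight $O(1/L)$ in this count, so there are $\gg N\log N$ solutions. The Theorem is proved. ∎
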